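\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\col}{\operatorname{col}}

\title{Graph pattern detection:\\
Nearly lossless hardness for almost all induced patterns, paths and cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exponent of the time needed to decide whether an $n$-node graph contains a fixed $k$-node pattern. The $k$-clique is the hardest pattern, and we ask how much easier the others can be. Let $2^{\mu N}$ be the optimal running time, up to subexponential factors, for Max-Cut with small integer weights on $N$ nodes. By a reduction of Williams, the exponent of $k$-Clique is at least $\mu k$. We prove the following.
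\begin{itemize}
\item Almost every $k$-node induced pattern has exponent at least $\mu k-O(\log^4k)$. The induced $k$-path and $k$-cycle have exponent at least $\mu k-O(\log k)$. So if Williams' reduction is asymptotically optimal, all of these patterns have the exponent of the $k$-clique, up to a factor $1-o(1)$. The known reductions from Clique give $\Theta(\mu k/\sqrt{\log k})$ for almost all patterns, and about $3\mu k/4$ for paths and cycles.
\item \emph{Every} $k$-node induced pattern is at least as hard as distinguishing graphs with a $t$-clique from graphs with no nearly complete $t$-node subgraph, for some $t\ge k/2-O(\log^2k)$. If the clique number or the independence number of the pattern is $o(k/\log k)$, then $t=k-o(k)$.
\item If $\mu>0$, then colorful detection of any pattern of average degree $d$ has exponent $\Omega(d)$. This was known under the Exponential Time Hypothesis, which has since been refuted.
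\end{itemize}
The main tool is a way to verify the interaction between two parts of a solution although no edge of the pattern sees both of them.
\end{abstract}

\section{Introduction}
In the graph pattern detection problem, a graph $H$ on $k$ nodes is fixed, and we must decide whether an $n$-node host graph $G$ contains a copy of $H$. An \emph{induced} copy preserves edges and non-edges, while a \emph{not necessarily induced} copy only has to preserve edges. In the \emph{colorful} version, the host comes with a partition into parts $V_i$, $i\in V(H)$, and we look for nodes $v_i\in V_i$ such that $v_iv_j\in E(G)$ whenever $ij\in E(H)$.

The \emph{exponent} of such a problem is the infimum of all $c\ge2$ for which it has a bounded-error randomized algorithm running in $O(n^c)$ time. We write $\ind(H)$ and $\col(H)$ for the exponents of the induced and colorful versions. We write $\alpha(H)$ for the independence number and $\bar H$ for the complement. Note that $\ind(H)=\ind(\bar H)$.

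Every $k$-node pattern satisfies $\ind(H)\le\ind(K_k)$ \cite{NP}. This paper asks how close to equality this is.

\subsection{Hardness of induced patterns}
Dalirrooyfard, Vuong and Vassilevska Williams \cite{DVV} asked what makes a pattern hard. They proved that a pattern is as hard as its largest clique, and, assuming Hadwiger's conjecture, as hard as a clique whose size is its chromatic number. This gave hardness $\sqrt k$ for all patterns and, without the conjecture, $\Theta(k/\log k)$ for almost all of them. Dalirrooyfard and Vassilevska Williams \cite{DV} replaced the chromatic number by the largest clique minor of the core. This gives $\Theta(k/\sqrt{\log k})$ for almost all patterns. They also obtained $3k/4-O(1)$ for paths and cycles, improving the $k/2$ of Floderus et al.\ \cite{FKLL}.

These reductions store each node of the unknown clique in a connected piece of the pattern, and they need an edge between every two pieces. They are therefore limited by clique minors, and the bounds for random patterns, paths and cycles have reached that limit.

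Several assumptions used in this area fell in 2026. Hadwiger's conjecture is false \cite{OAI}, although its linear relaxation is true \cite{NS}. The Exponential Time Hypothesis (ETH) was refuted, and so was the conjectured optimality of the Ne\v{s}et\v{r}il--Poljak algorithm; see \cite{JMN,Ring}. We therefore state our results as reductions, which hold whatever the true exponents are.

Our first source problem is to maximize a quadratic polynomial in $N$ variables over $\{0,1\}^N$, where the coefficients are integers of absolute value at most $W$. This is Max-Cut with integer weights, and it includes Max-2-SAT. Let $\mu$ be the infimum of all $c$ for which it has a randomized $2^{cN}(NW)^{O(1)}$ time algorithm. The instances may have $\Theta(N^2)$ terms, and the subexponential algorithms of \cite{Ring} do not cover them. To our knowledge it is open whether $\mu=0$. Williams' reduction \cite{Wil} splits the variables into $k$ blocks and shows that
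\[
\ind(K_k)\ge\mu k .
\]
We show that almost every pattern can take the place of the clique in this inequality.

Call $H$ \emph{$\beta$-diverse} if for every two nodes, at least $\beta k$ other nodes are adjacent to exactly one of the two.

\begin{theorem}\label{thm:diverse}
Let $H$ be a $\beta$-diverse pattern on $k\ge2$ nodes, and let $a=\min\{\alpha(H),\alpha(\bar H)\}$. Then
\[
\ind(H)\ \ge\ \mu k-O\big(\beta^{-4}(a+\log k)\log^3k\big),
\]
where the hidden constant is absolute.
\end{theorem}

For example, the loss is $O(\sqrt k\log^3k)$ for Paley graphs. For random patterns it is polylogarithmic, and the proof also gives a reduction from Clique itself.

\begin{corollary}\label{cor:random}
Fix $0<p<1$. With probability $1-o(1)$, a pattern $H$ drawn from $G(k,p)$ satisfies $\ind(H)\ge\mu k-O(\log^4k)$ and $\ind(H)\ge\ind(K_{\lfloor k/2\rfloor})$.
\end{corollary}

Paths and cycles are far from diverse, but they too can replace the clique.

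\begin{theorem}\label{thm:paths}
Let $H$ be a connected triangle-free pattern on $k\ge2$ nodes with maximum degree $d$, and suppose that $b$ nodes have degree less than $d$. Then
\[
\ind(H)\ \ge\ \mu(k-b-2)-(d^2+1)\log_2(k+1).
\]
In particular, for $k\ge4$ the induced $k$-path and $k$-cycle have exponent at least $\mu k-5\log_2(k+1)-4$.
\end{theorem}

The theorem also gives $\mu k-o(k)$ for square grids and hypercubes. Thus one of two things is true. Either random patterns, paths and cycles all have exponent $\ind(K_k)-o(k)$, or Max-Cut can be solved exponentially faster than by Williams' reduction combined with optimal clique algorithms.

Our next theorem applies to every pattern. Its source is an approximate form of Clique. In \emph{$(t,\delta)$-Near-Clique} we must accept graphs that have a $t$-clique, and reject graphs in which every $t$ nodes span more than $\delta t^2$ non-edges. The problem gets harder as $\delta$ decreases, and the theorem allows any constant $\delta$.

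\begin{theorem}\label{thm:all}
Fix $0<\delta<1$ and let $k$ be large enough. Let $H$ be any $k$-node pattern and let $a=\min\{\alpha(H),\alpha(\bar H)\}$. There is an integer
\[
t\ \ge\ \max\{\,k/2-O(\log^2k),\ k-O(a\log k)\,\}
\]
such that $(t,\delta)$-Near-Clique on $n$ nodes has a randomized $O(n^2)$ time reduction to $O(1)$ instances of induced $H$-detection on at most $n+k$ nodes. The constants in the bound on $t$ depend only on $\delta$.
\end{theorem}

So $t=k-O(\log k)$ for all matchings, trees, planar graphs and triangle-free graphs, and $t=k-o(k)$ unless $H$ has both a clique and an independent set of size $\Omega(k/\log k)$. The reduction also has an unconditional consequence. The corresponding exponent in \cite{DVV} was $\sqrt k/4$, under Hadwiger's conjecture.

\begin{corollary}\label{cor:circuits}
For every $k$-node pattern $H$, constant depth circuits that detect an induced $H$ do not have size $O(n^{(1/8-o(1))k})$. If $\min\{\alpha(H),\alpha(\bar H)\}=o(k/\log k)$, then $1/8$ can be replaced by $1/4$. The $o(1)$ terms are for $k\to\infty$.
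\end{corollary}

\subsection{Colorful and not necessarily induced patterns}
Theorems \ref{thm:diverse} and \ref{thm:paths} rest on the fact that Williams' reduction does not need all edges of the clique. In fact any $o(k^2)$ of them can be removed.

\begin{theorem}\label{thm:colorful}
\begin{enumerate}
\item If $H$ has $k$ nodes and at most $\varepsilon k^2$ non-edges, where $0<\varepsilon\le1$, then $\col(H)\ge\big(\mu-O(\sqrt\varepsilon\log(2/\varepsilon))\big)k$.
\item If $\mu>0$, then there is $c_0>0$ such that every pattern $H$ of average degree $d$ has $\col(H)\ge c_0d$.
\end{enumerate}
If $H$ is a core, both bounds also hold for not necessarily induced detection.
\end{theorem}

A \emph{core} is a graph all of whose endomorphisms are automorphisms. Almost all graphs are cores \cite{BP}. Hence, unless Max-Cut has subexponential algorithms, almost all patterns need $n^{\Omega(k)}$ time even in the not necessarily induced version. Part 2 was proved under ETH by Curticapean, D\"oring, Neuen and Wang \cite{CDNW}. Clique minors give only $\Omega(d/\sqrt{\log d})$ \cite{DV}.

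\paragraph{What we do not prove.}
We do not reduce exact $(k-o(k))$-Clique to these patterns. Our reductions with leading constant $1$ start from Max-Cut or from Near-Clique, and either might be easier than Clique. In particular Theorem \ref{thm:paths} does not subsume the $3k/4$ bound of \cite{DV}. We also do not determine whether the constant $1/2$ in Theorem \ref{thm:all} is optimal.

\paragraph{Related Work.}
Manurangsi, Rubinstein and Schramm \cite{MRS} proved an $n^{\Omega(k)}$ bound for all induced patterns under their Strongish Planted Clique Hypothesis. Like Theorem \ref{thm:all}, it exploits a gap between cliques and sparser subgraphs, but it does not track the constant in the exponent. Verbitsky and Zhukovskii \cite{VZ} showed that defining induced $H$-containment in first-order logic takes $(1/2-o(1))k$ variables. On the algorithmic side, Bl\"aser, Komarath and Sreenivasaiah \cite{BKS} detect induced $k$-paths and $k$-cycles combinatorially in $O(n^{k-2})$ time.

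We use several known ideas. Enforcing a linear equation by expanding its square into pairwise terms is the method of Abboud, Lewi and Williams \cite{ALW}. Representing some nodes of the pattern by single nodes of the host comes from \cite{FKLL,DVV}. The halving step in Lemma \ref{lem:rigid} is the standard bound on witness sets; see \cite{KLRS}. Section \ref{sec:dense} uses Marx's embeddings \cite{Marx}, Mader's minimal minor argument \cite{Mader} and dependent random choice \cite{FS}.

\section{Lower bounds for cliques with missing edges}\label{sec:blind}
Let $D$ be a graph on $[k]=\{1,\dots,k\}$, which we identify with its edge set. In this section we bound $\col(K_k-D)$ from below.

Split the variables of a quadratic polynomial into blocks $x_1,\dots,x_k\in\{0,1\}^m$. The terms between blocks $i$ and $j$ form a bilinear form $x_i^TAx_j$. Williams' reduction evaluates this form on the edge $ij$ of the pattern, which we cannot do if $ij\in D$. Instead we pick a set $S$ containing $j$, guess the integer vector $s=\sum_{l\in S}x_l$, and use
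\begin{equation}\label{eq:sub}
x_i^TAx_j=x_i^TAs-\sum_{l\in S\setminus\{j\}}x_i^TAx_l .
\end{equation}
The right side can be evaluated if $j$ is the only $D$-neighbor of $i$ in $S$. The guess can be verified if $S$ spans no edge of $D$. There are only $(|S|+1)^m$ possible guesses, and one guess serves many edges of $D$.

\begin{definition}
Given sets $S_1,\dots,S_r\subseteq[k]$, let $D_0=D$, and obtain $D_h$ from $D_{h-1}$ by deleting every edge $ij$ such that $j$ is the only $D_{h-1}$-neighbor of $i$ in $S_h$. The sets form a \emph{check sequence} for $D$ if each $S_h$ is independent in $D_{h-1}$, and $D_r$ has no edges. The \emph{cost} of the sequence is $\sum_h\log_2(|S_h|+1)$.
\end{definition}

For example, if $D$ is the path $1,2,\dots,k$, then the three residue classes modulo $3$ form a check sequence.

\begin{lemma}\label{lem:checks}
If $D$ has a check sequence of cost $w$, then $\col(K_k-D)\ge\mu k-w$.
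\end{lemma}

\begin{proof}
Let $P$ be the polynomial to be maximized. After adding fewer than $k$ dummy variables, it has $N=km$ variables, in blocks $x_1,\dots,x_k$. Say that a quadratic polynomial \emph{avoids} a graph $D'$ if, for every $ij\in D'$, it has no monomial with one variable from block $i$ and one from block $j$. Write $\|Q\|_1$ for the sum of the absolute values of the coefficients of $Q$.

Fix vectors $s_h\in\{0,\dots,|S_h|\}^m$ for $h=1,\dots,r$. There are $2^{wm}$ choices. \emph{Equation $h$} is $\sum_{l\in S_h}x_l=s_h$. We construct quadratic polynomials $P_r,P_{r-1},\dots,P_0$ such that $P_h$ avoids $D_h$, starting with $P_r=P$.

Given $P_h$, consider each edge $ij\in D_{h-1}\setminus D_h$, named so that $j$ is the only $D_{h-1}$-neighbor of $i$ in $S_h$. Note that $i\notin S_h$, since $S_h$ is independent. Replace the bilinear form of $P_h$ between blocks $i$ and $j$ by the right side of \eqref{eq:sub}, with $S=S_h$ and $s=s_h$. The new quadratic terms lie on pairs $il\notin D_{h-1}$. So the resulting polynomial $Q$ avoids $D_{h-1}$. Put
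\[
P_{h-1}=Q-(1+\|Q\|_1+\|P\|_1)\cdot\Big\|\sum_{l\in S_h}x_l-s_h\Big\|_2^2 .
\]
This also avoids $D_{h-1}$, because $S_h$ is independent. If $x$ satisfies equation $h$, then $P_{h-1}(x)=P_h(x)$. Otherwise $P_{h-1}(x)<-\|P\|_1\le\min P$.

Hence $P_0(x)=P(x)$ if $x$ satisfies all the equations. If $h$ is the first equation that fails, then $P_0(x)=P_{h-1}(x)<\min P$. Every $x$ satisfies all the equations for one choice of $(s_h)$. So $\max P$ is the largest value of $\max P_0$ over all choices.

Since $k$ and $r$ are constants, $P_0$ has integer coefficients of size $(NW)^{O(1)}$. Since it avoids $D$, we can write
\[
P_0(x)=\sum_if_i(x_i)+\sum_{ij\notin D}f_{ij}(x_i,x_j).
\]
Enumerate the $(NW)^{O(1)}$ possible lists of values $(y_i),(y_{ij})$ of these terms. For each list build a graph with parts $V_i=\{x_i:f_i(x_i)=y_i\}$, joining $x_i$ to $x_j$ for $ij\notin D$ when $f_{ij}(x_i,x_j)=y_{ij}$. The list is attained if and only if this graph has a colorful $K_k-D$.

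Each graph has at most $k2^m$ nodes. So an $O(n^c)$ time algorithm with $c\ge2$ computes $\max P$ in time $2^{(w+c)m}(NW)^{O(1)}$, including the repetitions needed to reduce its error. Thus $\mu\le(w+c)/k$.
\end{proof}

\begin{lemma}\label{lem:cost}
Let $k\ge2$.
\begin{enumerate}
\item If $D$ has maximum degree at most $d$, where $d\ge1$ is an integer, then it has a check sequence of cost at most $\min\{d^2+1,\lceil16d\ln k\rceil\}\cdot\log_2(k+1)$.
\item If $D$ has at most $\varepsilon k^2$ edges, where $0<\varepsilon\le1$, then it has a check sequence of cost $O(k\sqrt\varepsilon\log(2/\varepsilon))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient each edge $ij$ arbitrarily. Say that an independent set \emph{serves} $ij$ if $j$ is the only neighbor of $i$ in it. Deleting other edges does not affect this property.

(1) It suffices to find that many independent sets which together serve every edge. Color $D$ greedily with $d^2+1$ colors so that nodes at distance at most $2$ get different colors. Then the class of $j$ serves $ij$.

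For the other bound, select each node with probability $1/(2d)$, and keep the selected nodes that have no selected neighbor. This set serves $ij$ if $j$ is selected and no other node of $N(i)\cup N(j)$ is. That has probability at least $\frac1{2d}(1-\frac1{2d})^{2d}\ge\frac1{8d}$. After $\lceil16d\ln k\rceil$ independent trials, a given edge is unserved with probability at most $k^{-2}$. There are fewer than $k^2$ edges, so some outcome serves them all.

(2) We describe a round that reduces the bound on the number of edges to $\varepsilon k^2/2$. We may assume $D$ has an edge, so $\sqrt\varepsilon k\ge1$. First use the set $\{j\}$ for each of the at most $2\sqrt\varepsilon k$ nodes $j$ of degree more than $\sqrt\varepsilon k$. Each such set costs $1$ and deletes all edges at $j$.

Next color the nodes independently and uniformly with $q=\lceil4\sqrt\varepsilon k\rceil\le5\sqrt\varepsilon k$ colors. From each class drop the nodes that have a neighbor in the same class. A remaining edge $ij$ is served unless another node of $N(i)\cup N(j)$ has the color of $j$. That has probability at most $2\sqrt\varepsilon k/q\le1/2$. So for some coloring these $q$ sets delete at least half of the remaining edges. By concavity they cost at most $q\log_2(1+k/q)$.

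The round costs $O(k\sqrt\varepsilon\log(2/\varepsilon))$. Repeat it with $\varepsilon/2,\varepsilon/4,\dots$ until no edge is left. The sum of the costs has the same order.
\end{proof}

Lemma \ref{lem:checks} and Lemma \ref{lem:cost}(2) prove part 1 of Theorem \ref{thm:colorful}.

\section{Lower bounds for induced patterns}
An induced pattern can test a pair of blocks with an edge or with a non-edge, so in principle all pairs are available. The difficulty is that a copy of $H$ need not take one node from each part. We force it to do so by fixing the adjacency on a sparse set $D$ of pairs of parts. Those pairs then test nothing, and Section \ref{sec:blind} shows that we can afford this.

\subsection{Simple case: paths and cycles}
\begin{proof}[Proof of Theorem \ref{thm:paths}]
Let $Z$ consist of the $b$ nodes of degree less than $d$ and both ends of one edge. Let $D=H-Z$, which has $k'\ge k-b-2$ nodes. If $k'<2$ there is nothing to prove. Let $G$ be an instance of colorful $(K_{k'}-D)$-detection, with parts $V_i$ for $i\notin Z$.

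For each $i\in Z$ add a part $V_i$ with a single node. Define $G^*$ on the union of all parts as follows. Every part is a clique. If $ij\in E(H)$, then $V_i$ is completely joined to $V_j$. If $i\neq j$ and $ij\notin E(H)$, then $u\in V_i$ and $v\in V_j$ are adjacent exactly when $i,j\notin Z$ and $uv\notin E(G)$. A colorful $K_{k'}-D$ in $G$, together with the added nodes, induces $H$ in $G^*$.

Conversely, take an induced copy of $H$ in $G^*$, with $m_i$ nodes in $V_i$. If $ij\in E(H)$ then $V_i\cup V_j$ is a clique, so $m_i+m_j\le2$ because $H$ is triangle-free. Also $m_i\le1$ for $i\in Z$. Therefore
\[
dk=\sum_{ij\in E(H)}(m_i+m_j)+\sum_i(d-\deg i)\,m_i\ \le\ 2|E(H)|+\sum_i(d-\deg i)=dk .
\]
So $m_i+m_j=2$ on every edge. On the edge chosen for $Z$ both terms equal $1$, and by connectivity all $m_i$ equal $1$.

The copy thus has one node $v_i$ in each part, and $v_iv_j$ is an edge for every $ij\in E(H)$. It has only $|E(H)|$ edges, so it has no others. Hence the nodes $v_i$ with $i\notin Z$ form a colorful $K_{k'}-D$ in $G$. We conclude that $\ind(H)\ge\col(K_{k'}-D)$, and Lemmas \ref{lem:checks} and \ref{lem:cost}(1) finish the proof.
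\end{proof}

\subsection{General case}
Write $H(x,y)\in\{0,1\}$ for adjacency in $H$, with $H(x,x)=0$. Let $D$ be a graph on $V(H)$, and let $G$ be a graph with parts $V_i$, $i\in V(H)$. The graph $G^*=G[H,D]$ has the same nodes as $G$, and for $u\in V_i$, $v\in V_j$,
\[
G^*(u,v)=\begin{cases}H(i,j)&\text{if $i=j$, or $ij\in D$, or $uv\in E(G)$,}\\ 1-H(i,j)&\text{otherwise.}\end{cases}
\]
A colorful $K_{|V(H)|}-D$ in $G$ induces $H$ in $G^*$.

To study the other direction, let $X\subseteq V(H)$ and $\varphi:X\to V(H)$. A pair $xy$ in $X$ is \emph{flipped} if $H(\varphi x,\varphi y)\ne H(x,y)$. The map $\varphi$ is \emph{$D$-valid} if no flipped pair has $\varphi x=\varphi y$ or $\varphi x\,\varphi y\in D$. The fibers of a valid map are independent sets. The following is immediate from the definition of $G^*$.

\begin{fact}\label{fact}
Let $\psi$ embed $H[X]$ as an induced subgraph of $G[H,D]$, and let $\varphi x$ be the index of the part containing $\psi x$. Then $\varphi$ is $D$-valid. If $xy$ is not flipped, $\varphi x\ne\varphi y$ and $\varphi x\,\varphi y\notin D$, then $\psi x\,\psi y\in E(G)$.
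\end{fact}

For a random $D$, valid maps flip few pairs. A union bound over all maps is too weak to show this when the fibers are large, so we take a union bound over small samples of a map.

\begin{lemma}\label{lem:sample}
Let $H$ have $t\ge3$ nodes. Let $0<\theta\le1/3$ and $0<p\le1$, and let $\ell$ be an integer with $p\theta(\ell-1)\ge6\ln t$. Draw $D$ from $G(t,p)$. With probability at least $1-2t^{-\ell}$, every $D$-valid map $\varphi:X\to V(H)$ with $\ell\,\alpha(H)\le\theta|X|$ satisfies the following.
\begin{enumerate}
\item At most $2\theta|X|^2$ pairs are flipped.
\item If $p\le\theta$, then at most $2\theta|X|^2$ pairs are mapped to edges of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\binom\ell2$, so that $e^{-p\theta L}\le t^{-3\ell}$. Consider a list $(x_1,y_1),\dots,(x_\ell,y_\ell)$ of pairs of nodes in which the $y_i$ are distinct. Call it \emph{bad} in either of two cases.
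\begin{itemize}
\item At least $\theta L$ index pairs have $H(x_i,x_j)\ne H(y_i,y_j)$, and none of these has $y_iy_j\in D$. This has probability at most $e^{-p\theta L}$.
\item We have $p\le\theta$, and at least $2\theta L$ index pairs have $y_iy_j\in D$. By the Chernoff bound this has probability at most $e^{-\theta L/3}\le e^{-p\theta L}$.
\end{itemize}
There are at most $t^{2\ell}$ lists, so with probability at least $1-2t^{-\ell}$ none is bad. Assume this, and let $\varphi$ be as in the statement.

Choose $x_1,\dots,x_\ell$ in turn, each uniformly among the nodes of $X$ whose image differs from all earlier images. At most $\ell\,\alpha(H)\le\theta|X|$ nodes are excluded at any step. So, given the past, each $x_i$ is within total variation distance $\theta$ of uniform on $X$. Hence for $i<j$ the pair $(x_i,x_j)$ is within distance $2\theta$ of uniform on $X^2$.

The list $(x_i,\varphi x_i)_{i\le\ell}$ is not bad and $\varphi$ is valid. So less than a $\theta$ fraction of the pairs $x_ix_j$ are flipped. Taking expectations, at most a $3\theta$ fraction of the ordered pairs in $X^2$ are flipped. In the same way, if $p\le\theta$, at most a $4\theta$ fraction are mapped to $D$. Passing to unordered pairs gives both claims.
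\end{proof}

For an arbitrary pattern we first set aside the large independent sets, and represent their nodes by single nodes of the host. Let $\alpha_J(H)$ be the largest number of nodes covered by $J$ independent sets.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Put
\[
\theta=\delta/6,\qquad \rho=\theta/6,\qquad \ell=\lceil6\theta^{-2}\ln k\rceil+1,\qquad J=2^{\lceil1/\rho\rceil}\ell=O(\log k).
\]
A clique and an independent set share at most one node, so $\alpha_J(H)+\alpha_J(\bar H)\le k+J^2$. By complementing the pattern and the final host, we may assume $\alpha_J(H)\le\alpha_J(\bar H)$. Then
\begin{equation}\label{eq:alphaJ}
\alpha_J(H)\le\min\{(k+J^2)/2,\ Ja\}.
\end{equation}

Let $I_1,I_2,\dots$ be obtained by repeatedly removing a maximum independent set from $H$, with $I_i$ empty once nothing is left. For $j=\ell,2\ell,4\ell,\dots,J/2$, the sets $I_{j+1}\cup\dots\cup I_{2j}$ are disjoint. So one of them has at most $\rho k$ nodes; fix that $j$. Let $Z=I_1\cup\dots\cup I_{2j}$, let $F=H-Z$, and let $t=|V(F)|$. The sizes $|I_i|$ do not increase, so
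\[
\alpha(F)\le|I_{2j}|\le\rho k/j .
\]
Since $t\ge k-\alpha_J(H)$, inequality \eqref{eq:alphaJ} gives the claimed bound on $t$. In particular $t\ge k/3$ for large $k$. Fix a graph $D$ on $V(F)$ that satisfies Lemma \ref{lem:sample} for $F$, with $p=\theta$.

Given $G$ with $n\ge t$ nodes, assign its nodes independently at random to parts $V_i$, $i\in V(F)$. Form $G^*$ from $G[F,D]$ by adding a copy of $H[Z]$, and joining $z\in Z$ to all of $V_i$ whenever $zi\in E(H)$. If $G$ has a $t$-clique, then it is colorful with probability $t!/t^t$, and in that case $G^*$ has an induced $H$. A constant number of repetitions makes this likely.

Conversely, suppose $\psi$ embeds $H$ as an induced subgraph of $G^*$. Let $X$ be the set of nodes of $F$ that $\psi$ does not send into $Z$. As $Z$ is covered by $2j$ independent sets,
\[
t-|X|\le2j\,\alpha(F)\le2\rho k\le\theta t .
\]
So $|X|\ge k/6$, and $\ell\,\alpha(F)\le\rho k\le\theta|X|$. By Fact \ref{fact}, the part map $\varphi:X\to V(F)$ is $D$-valid, and Lemma \ref{lem:sample} applies to it.

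By Fact \ref{fact} again, each non-edge of $G$ inside $\psi(X)$ comes from a pair that is flipped, or mapped to $D$, or mapped into one part. There are at most $2\theta t^2$, $2\theta t^2$ and $\alpha(F)\,t\le\theta t^2$ such pairs, respectively. Extend $\psi(X)$ arbitrarily to $t$ nodes of $G$, which adds at most $\theta t^2$ non-edges. We have found $t$ nodes with at most $6\theta t^2=\delta t^2$ non-edges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circuits}]
We use the following theorem of Rossman \cite{Ros}. Let $f$ be computed by constant depth circuits of size $O(n^c)$, where $c>1/2$. Let $t$ be a constant and let $0<\sigma\le1/(2c-1)$. Draw $G$ from $G(n,n^{-\sigma})$ and let $A$ be a uniformly random set of $t$ nodes. Then with probability $1-o(1)$, adding a clique on $A$ does not change $f(G)$.

Fix $\delta$, and use the reduction above with a fixed balanced partition. Each adjacency of $G^*$ is a constant, an adjacency of $G$, or the negation of one. So circuits of size $O(n^c)$ for $H$ give circuits of size $O(n^c)$ for a function $f$ that accepts graphs with a colorful $t$-clique and rejects the no-instances of $(t,\delta)$-Near-Clique.

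Let $\sigma=1/(2c-1)$. If $\sigma(\binom t2-\delta t^2)>t$, then by a union bound $G$ is a no-instance with probability $1-o(1)$. But $A$ is colorful with probability bounded away from $0$, which contradicts Rossman's theorem. Hence $2c-1\ge(t-1)/2-\delta t$, and so $c\ge(1/4-\delta/2)t$. Now use the bounds on $t$ and let $\delta$ tend to $0$ slowly with $k$.
\end{proof}

\subsection{An exact reduction for diverse patterns}
A reduction from an exact problem cannot tolerate a single unintended flip. For diverse patterns we can rule all of them out, and still keep $D$ sparse.

\begin{lemma}\label{lem:rigid}
Let $H$ be a $\beta$-diverse pattern on $k\ge2$ nodes with $\alpha(H)=a$. There is a graph $D$ on $V(H)$ of maximum degree $O(\beta^{-4}(a+\log k)\log k)$ such that $\ind(H)\ge\col(K_k-D)$.
\end{lemma}

\begin{proof}
Let $V=V(H)$ and $d=C\beta^{-4}(a+\ln k)\ln k$, where $C$ is a large absolute constant. If $d\ge k$, take $D$ complete; then $\col(K_k-D)=2$. So assume $d<k$, which in particular makes $k$ large. Draw $D_0$ from $G(k,p)$ with $p=d/k$.

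For a map $\varphi:V\to V$, call a node \emph{heavy} if it is in at least $\beta k/10$ flipped pairs, and \emph{light} otherwise. Call $\varphi$ \emph{tame} if its fibers are independent sets and it has at most $\beta k/20$ heavy nodes. These notions do not depend on $D_0$.

\medskip\noindent\textbf{Step one: valid maps are tame.}
Apply Lemma \ref{lem:sample} with $\theta=\beta^2/800$ and $\ell=\lfloor\theta k/a\rfloor$. Since $d<k$ we have $\theta k/a\ge4$, so $p\theta(\ell-1)\ge d\theta^2/(2a)\ge6\ln k$. With probability at least $1-2/k$, every $D_0$-valid map on $V$ flips at most $2\theta k^2$ pairs. It then has at most $40\theta k/\beta=\beta k/20$ heavy nodes.

\medskip\noindent\textbf{Step two: there are few tame maps.}
Let $\varphi$ be tame. If $\varphi x=\varphi y$ with $x\neq y$, and $z$ is adjacent to exactly one of $x,y$, then $xz$ or $yz$ is flipped. There are at least $\beta k$ such $z$. So $\varphi$ is injective on the light nodes, and its image misses at most $\beta k/20$ nodes.

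For a light node $x$ and any node $y$, let $\Delta(x,y)$ be the fraction of $z\in V$ with $H(x,z)\ne H(y,\varphi z)$. Then $\Delta(x,\varphi x)<\beta/10$. If $y\ne\varphi x$, then by diversity at least $(\beta-\beta/20)k$ nodes $z$ have $H(y,\varphi z)\ne H(\varphi x,\varphi z)$. Fewer than $\beta k/10$ of them form a flipped pair with $x$. So $\Delta(x,y)\ge0.85\beta$.

Let $q=\lceil18\beta^{-2}\ln k\rceil$, and sample $z_1,\dots,z_q\in V$ independently and uniformly. By Hoeffding's inequality, the sample estimate of a given $\Delta(x,y)$ is off by more than $\beta/3$ with probability at most $2k^{-4}$. So for some sample, for every light $x$, the node $\varphi x$ is the only $y$ whose estimate is below $\beta/2$. Thus $\varphi$ is determined by the pairs $(z_i,\varphi z_i)$ together with the pairs $(x,\varphi x)$ for heavy $x$. It follows that at most $k^{2q+2h}$ tame maps have exactly $h$ heavy nodes.

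\medskip\noindent\textbf{Step three: valid maps are bijections.}
Let $\varphi$ be tame with $h\ge1$ heavy nodes. These have at least $\lceil h/a\rceil$ distinct images. Each heavy $x$ forms a flipped pair with at least $\beta k/20$ light nodes. The images of those light nodes are distinct, and they differ from $\varphi x$ because the fibers are independent. So the flipped pairs are mapped onto at least $\lceil h/a\rceil\beta k/40$ distinct pairs. For $\varphi$ to be valid, none of these may lie in $D_0$. This has probability at most
\[
\exp\big(-\lceil h/a\rceil\beta d/40\big)\ \le\ \exp\big(-\tfrac C{40}\beta^{-3}(h+\ln k)\ln k\big)\ \le\ k^{-(2q+2h+2)} .
\]
Summing over $\varphi$ and $h$, with probability at least $1-1/k$ no such map is valid. By the Chernoff bound, $D_0$ has maximum degree at most $2d$ with probability at least $1-1/k$.

Fix $D_0$ for which these two events and the event of step one all hold. Then every $D_0$-valid map on $V$ is tame and has no heavy node. By step two it is a bijection, and there are at most $k^{2q}$ such maps.

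\medskip\noindent\textbf{Step four: isolating one labeling.}
Let $\mathcal F$ be the set of labeled graphs $\varphi(H)$ on $V$, over all $D_0$-valid bijections $\varphi$. It contains $H$, and all its members agree with $H$ on the pairs in $D_0$. Start with $D=D_0$. While more than one member remains, pick a pair on which two remaining members differ, and add it to $D$. Split the remaining members by their value on this pair, and keep a smaller class. After at most $2q\log_2k$ steps one graph $H'$ remains. It is the only member of $\mathcal F$ that agrees with $H'$ on $D$. The maximum degree of $D$ is at most $2d+2q\log_2k$, as required.

Let $G$ be an instance of colorful $(K_k-D)$-detection, and let $G^*=G[H',D]$. A solution in $G$ induces $H'\cong H$ in $G^*$. Conversely, take an induced copy of $H$ in $G^*$, with part map $\varphi$. Then $H(x,y)=H'(\varphi x,\varphi y)$ whenever $\varphi x=\varphi y$ or $\varphi x\,\varphi y\in D$. Since $H'$ agrees with $H$ on $D_0$, the map $\varphi$ is $D_0$-valid. So it is a bijection, and $\varphi(H)$ is a member of $\mathcal F$ that agrees with $H'$ on $D$. Hence $\varphi(H)=H'$.

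The copy therefore consists of nodes $v_i\in V_i$ with $G^*(v_i,v_j)=H'(i,j)$ for all $i,j$. For distinct $i,j$ with $ij\notin D$, this means $v_iv_j\in E(G)$. So $G$ has a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diverse}]
Diversity is preserved under complementation, so assume $\alpha(H)=a$. Take $D$ from Lemma \ref{lem:rigid}. By Lemma \ref{lem:cost}(1) it has a check sequence of cost $O(\beta^{-4}(a+\log k)\log^3k)$. Apply Lemma \ref{lem:checks}.
\end{proof}

For the reduction from Clique, and again in the next section, we need the standard embedding lemma of \cite{Marx}. Two sets of nodes \emph{touch} if they intersect or are joined by an edge.

\begin{lemma}\label{lem:embed}
Let $B_u$, $u\in V(F)$, be nonempty connected sets of nodes of $H$. Suppose that $B_u$ and $B_v$ touch whenever $uv\in E(F)$, and that every node of $H$ is in at most $M$ of the sets. Then $\col(F)\le M\col(H)$. In particular, $\col(F)\le\col(H)$ if $F$ is a minor of $H$.
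\end{lemma}

\begin{proof}
Take an instance for $F$ with parts $V_u$. The part for $w\in V(H)$ consists of the ways to choose a node of $V_u$ for each $u$ with $w\in B_u$, such that the required edges among the chosen nodes are present. Two such choices are adjacent if they agree on their common indices and the required edges between them are present. Since $B_u$ is connected, a colorful $H$ makes a single choice for each $u$. Since the sets touch, every edge of $F$ is verified. Conversely, a colorful $F$ gives a colorful $H$ by restriction. The new instance has $O(n^M)$ nodes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
With probability $1-o(1)$, the pattern has $\alpha(H)=O(\log k)$ and is $p(1-p)$-diverse. So the first bound follows from Theorem \ref{thm:diverse}.

For the second, the graph $D$ of Lemma \ref{lem:rigid} has maximum degree $d=O(\log^2k)$. Call two nodes \emph{far} if their distance in $D$ is at least $3$. Every node is far from at least $k-1-d^2\ge k/2$ others. By Dirac's theorem the far pairs contain a Hamilton cycle, and hence $\lfloor k/2\rfloor$ disjoint pairs. Each of these is an edge of $K_k-D$. No node is $D$-adjacent to both ends of a far pair, so any two of the pairs touch in $K_k-D$. Lemma \ref{lem:embed} gives $\ind(H)\ge\col(K_{\lfloor k/2\rfloor})$. Finally, Clique reduces to colorful Clique by using a copy of the node set as each part.
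\end{proof}

\section{Patterns of large average degree}\label{sec:dense}
We finish the proof of Theorem \ref{thm:colorful}. The factor $\sqrt{\log d}$ in the size of clique minors is the price of making \emph{all} pairs of branch sets touch. By part 1 it is enough that most pairs touch, and this costs only a constant factor.

\begin{proof}[Proof of Theorem \ref{thm:colorful}, part 2]
By part 1, we can fix $0<\eta<1/3$ such that every graph $F$ on $t$ nodes with at most $3\eta t^2$ non-edges has $\col(F)\ge\mu t/2$. Put $\lambda=\eta^{-1}\ln(1/\eta)$ and $M=\lceil\lambda/\eta\rceil$. Exponents are at least $2$, so we may assume that $g=\lfloor d/2\rfloor$ is at least $\lambda$.

Among the nonempty minors of $H$ with $|E|\ge g|V|$, take one that minimizes $|V|+|E|$. It has exactly $g|V|$ edges and no isolated node. Each of its edges lies in at least $g$ triangles, as otherwise we could contract that edge. Let $R$ be the graph induced by the neighborhood of a node of minimum degree. Then $R$ is a minor of $H$ with $r\le2g$ nodes and minimum degree at least $g\ge r/2$.

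Call a pair of nodes of $R$ \emph{poor} if they have fewer than $\eta r$ common neighbors. A poor pair lies in the neighborhood of a random node with probability less than $\eta$. So some neighborhood $U$ contains at most $\eta r^2/2\le2\eta|U|^2$ poor pairs, and $|U|\ge g$.

Let each $u\in U$ \emph{claim} each of its neighbors in $R$ independently with probability $\lambda/r$. Let $B_u$ consist of $u$ and those nodes claimed by $u$ that are claimed at most $M$ times in total. Each $B_u$ is connected, and each node is in at most $M+1$ of these sets.

Suppose the pair $u,v\in U$ is not poor. The probability that $u$ claims no common neighbor is at most $e^{-\eta\lambda}=\eta$. Otherwise, consider the first common neighbor that it claims. By Markov's inequality, this node is claimed by $M$ or more other nodes with probability at most $\lambda/M\le\eta$. So $B_u$ and $B_v$ touch with probability at least $1-2\eta$.

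Hence for some outcome at most $3\eta|U|^2$ pairs fail to touch. Let $F$ be the graph of touching pairs on $U$. By Lemma \ref{lem:embed},
\[
\col(H)\ \ge\ \col(R)\ \ge\ \frac{\col(F)}{M+1}\ \ge\ \frac{\mu g}{2(M+1)} .\qedhere
\]
\end{proof}

The statement about cores is standard \cite{Marx}. Given a colorful instance, delete the edges inside parts and between parts that are not adjacent in $H$. The part map of any copy of $H$ is now an endomorphism of $H$. If $H$ is a core, this map is an automorphism, and so the copy is a colorful solution.

\begin{thebibliography}{99}
\small
\bibitem{ALW} A. Abboud, K. Lewi and R. Williams. Losing weight by gaining edges. ESA 2014.
\bibitem{BKS} M. Bl\"aser, B. Komarath and K. Sreenivasaiah. Graph pattern polynomials. FSTTCS 2018. arXiv:1809.08858.
\bibitem{BP} A. Bonato and P. Pra{\l}at. The good, the bad, and the great: homomorphisms and cores of random graphs. \emph{Discrete Mathematics} 309, 2009.
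\bibitem{CDNW} R. Curticapean, S. D\"oring, D. Neuen and J. Wang. Can you link up with treewidth? arXiv:2410.02606.
\bibitem{DV} M. Dalirrooyfard and V. Vassilevska Williams. Induced cycles and paths are harder than you think. FOCS 2022. arXiv:2209.01873.
\bibitem{DVV} M. Dalirrooyfard, T. D. Vuong and V. Vassilevska Williams. Graph pattern detection: hardness for all induced patterns and faster non-induced cycles. STOC 2019. arXiv:1904.03741.
\bibitem{FKLL} P. Floderus, M. Kowaluk, A. Lingas and E.-M. Lundell. Induced subgraph isomorphism: are some patterns substantially easier than others? \emph{Theoretical Computer Science} 605, 2015.
\bibitem{FS} J. Fox and B. Sudakov. Dependent random choice. \emph{Random Structures \& Algorithms} 38, 2011.
\bibitem{JMN} A. Jabal Ameli, N. Mohrin and J. Nederlof. Counting 6-cliques in $O(n^{5.97})$ time and $O(\log n)$ space. arXiv:2611.24750.
\bibitem{KLRS} E. Kushilevitz, N. Linial, Y. Rabinovich and M. Saks. Witness sets for families of binary vectors. \emph{Journal of Combinatorial Theory, Series A} 73, 1996.
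\bibitem{Mader} W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Mathematische Annalen} 174, 1967.
\bibitem{MRS} P. Manurangsi, A. Rubinstein and T. Schramm. The strongish planted clique hypothesis and its consequences. ITCS 2021. arXiv:2011.05555.
\bibitem{Marx} D. Marx. Can you beat treewidth? \emph{Theory of Computing} 6, 2010.
\bibitem{NP} J. Ne\v{s}et\v{r}il and S. Poljak. On the complexity of the subgraph problem. \emph{Commentationes Mathematicae Universitatis Carolinae} 26, 1985.
\bibitem{NS} S. Norin and R. Steiner. A proof of the Linear Hadwiger Conjecture. arXiv:2610.05291.
\bibitem{OAI} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, github.com/openai/math, 2026.
\bibitem{Ring} A refutation of \#ETH via ring CSPs, and its algorithmic consequences. arXiv:2612.34699.
\bibitem{Ros} B. Rossman. On the constant-depth complexity of $k$-clique. STOC 2008.
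\bibitem{VZ} O. Verbitsky and M. Zhukovskii. On the first-order complexity of induced subgraph isomorphism. \emph{Logical Methods in Computer Science} 15, 2019.
\bibitem{Wil} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoretical Computer Science} 348, 2005.
\end{thebibliography}

\end{document}
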